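# Glimm's theorem for systems with crossing characteristic speeds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove global existence of entropy solutions with small total variation for $n\times n$ systems of conservation laws whose characteristic speeds cross. We assume a smooth eigenbasis, smooth shock curves, and a transversality condition on the linearly degenerate speeds. Examples show that none of these assumptions can be deleted, and that Lipschitz dependence in $L^1$ fails in this class. The method also gives global solutions for the elastic string at coinciding wave speeds, for the full Euler equations in a duct with flow reversal, and for the Baer–Nunziato model near velocity equilibrium.

## 1. The problem and the results

Consider
$$u_t+f(u)_x=0,\qquad u(0,\cdot)=\bar u, \tag{1.1}$$
where $f$ is smooth on a ball $\Omega\subset\mathbb R^n$ centred at $u^*$. Does Glimm's existence theorem survive when eigenvalues of $Df$ cross at $u^*$?

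### What was known

Glimm [G] proved global existence for small BV data when the system is strictly hyperbolic and each field is genuinely nonlinear (GNL) or linearly degenerate (LD). Bianchini and Bressan [BB] removed the condition on the fields but kept strict hyperbolicity. The results I know beyond strict hyperbolicity are of three kinds.

- **Constant multiplicity or non-interacting waves.** See Freistühler [F1], Reiff [R] and Kearsley–Reiff [KR].
- **Special systems.** Temple [T], Freistühler [F2], Hong–Temple [HT] and Chen–Kan [CK] treat coinciding speeds for classes of $2\times2$ systems and for a rotationally invariant model. Keyfitz and Kranzer [KK] solved the Riemann problem for the planar elastic string with crossing speeds. Reiff's existence theorem for the string assumes constant multiplicity.
- **Stationary sources.** The BV theory of Liu [L1] and its extensions [AGG, CM, CGH] require all speeds to stay away from zero. For the full Euler equations in a duct, this excludes a gas at rest. The near-sonic result [CHHQ] assumes positive velocity and a dissipativity condition. Compensated compactness results such as [Ts] concern isentropic flow.

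I know of no general $n\times n$ existence theorem that allows interacting families to cross.

### What is new

We make three assumptions near $u^*$.

**(H1)** There is a smooth splitting $\mathbb R^n=E_1(u)\oplus\dots\oplus E_m(u)$ with $Df(u)=\lambda_i(u)\,\mathrm{Id}$ on $E_i(u)$. Each family is either GNL ($\dim E_i=1$ and $d\lambda_i\ne0$ on $E_i$) or LD ($E_i$ is integrable and $\lambda_i$ is constant on its leaves). The $\lambda_i$ need not be ordered or distinct.

**(H2)** Each GNL family has a smooth shock curve. That is, there are smooth $H_i(u,\theta)$ and $\mu_i(u,\theta)$ such that $H_i(u,0)=u$, the vector $\partial_\theta H_i(u,0)$ spans $E_i(u)$, and
$$f(H_i)-f(u)=\mu_i\,(H_i-u).$$

**(H3)** If several LD families have the same speed at $u^*$, the gradients of their speeds at $u^*$ are affinely independent.

For a simple eigenvalue, (H2) is Lax's theorem. Thus Glimm's hypotheses imply (H1)–(H3).

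**Theorem 1.** *Assume (H1)–(H3). There are $\delta,C>0$ such that, whenever*
$$|\bar u(-\infty)-u^*|+\operatorname{TV}\bar u\le\delta, \tag{1.2}$$
*problem (1.1) has a global weak solution with*
$$\operatorname{TV}u(t)\le C\operatorname{TV}\bar u,\qquad \|u(t)-u(t')\|_{L^1}\le C|t-t'|\operatorname{TV}\bar u . \tag{1.3}$$
*It satisfies $\eta(u)_t+q(u)_x\le0$ for every smooth entropy pair on $\Omega$ with $\eta$ convex.*

Any number of families may meet at $u^*$. No assumption is made on wave interactions, and no coordinate system of Riemann invariants is needed.

Section 4 treats the string, the duct (Theorem 2) and the Baer–Nunziato model (Theorem 3). Section 5 contains the counterexamples. I do not prove uniqueness, and I do not treat Jordan blocks, such as sonic flow in a nozzle.

### The idea

Two waves with nearly equal speeds can be driven across each other arbitrarily often by other waves of small total strength. Glimm's potential pays for only one crossing.

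Ancona, Marson and Spinolo [AMS] met the same difficulty for a wave that repeatedly hits a characteristic boundary. Their reflection estimate involves strength times incoming speed, and they pay for that term with the potential $\sum|s_\alpha|[\sigma_\alpha]^-$.

We treat every front as a characteristic boundary for the fronts of all other families. This leads to the potential
$$\sum|s_\alpha||s_\beta|[\sigma_\alpha-\sigma_\beta]^+ .$$
(Angle weights within a single family go back to Liu [L2].) The potential is useful only if crossing errors are proportional to the relative speed. In Section 3 we show that the conservation form forces this, once strengths are measured correctly.

## 2. Wave systems and front tracking

All constructions are local, and neighbourhoods are shrunk finitely many times without comment.

### 2.1 Wave systems

Let $W_i(u,s)\in\mathbb R^n$ and $\sigma_i(u,s)\in\mathbb R$ be smooth near $(u^*,0)\in\mathbb R^n\times\mathbb R^{d_i}$, with $W_i(u,0)=u$. They are the right state and the speed of the $i$-wave with left state $u$ and strength $s$. Put $\lambda_i=\sigma_i(\cdot,0)$.

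For $i\ne j$, compare an $i$-wave followed by a $j$-wave with the same waves in the opposite order:
$$\begin{aligned}
\Delta&=\sigma_i(u,s)-\sigma_j(W_i(u,s),r),\\
R_0&=W_j(W_i(u,s),r)-W_i(W_j(u,r),s),\\
R_1&=\sigma_i(W_j(u,r),s)-\sigma_i(u,s),\\
R_2&=\sigma_j(u,r)-\sigma_j(W_i(u,s),r).
\end{aligned}$$
We call $(W_i,\sigma_i)_{i\le m}$ a *wave system* if the following hold.

**(W1)** The map $(s_1,\dots,s_m)\mapsto\sum_i D_sW_i(u^*,0)s_i$ is an isomorphism onto $\mathbb R^n$.

**(W2)** Each family is of one of two types. For a *contact family*, $\lambda_i(u)=\sigma_i(u,s)=\lambda_i(W_i(u,s))$. For a *shock family*, $d_i=1$, and both $\sigma_i(u,s)-\lambda_i(u)$ and $\lambda_i(W_i(u,s))-\sigma_i(u,s)$ have the sign of $s$.

**(W3)** For all $i\ne j$,
$$|R_0|\le C|s||r||\Delta|,\qquad |R_1|\le C|r||\Delta|,\qquad |R_2|\le C|s||\Delta| .$$

**Lemma 2.1.** *Condition (W3) holds for the pair $(i,j)$ in each of these cases:*

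*(a) $\lambda_i(u^*)\neq\lambda_j(u^*)$;*

*(b) $d\lambda_i(u^*)\ne d\lambda_j(u^*)$, and $R_0,R_1,R_2$ vanish wherever $\Delta=0$.*

*Proof.* The functions $R_0,R_2$ vanish for $s=0$, and $R_0,R_1$ vanish for $r=0$. In case (a), $|\Delta|$ is bounded below, so this suffices. In case (b), $(\Delta,s,r)$ is part of a coordinate system on $(u,s,r)$-space. Apply the fundamental theorem of calculus successively in these coordinates. ∎

### 2.2 Four moves and a functional

Fix a wave system. A *configuration* is a finite list of states $u_0,\dots,u_M$ with positions $x_1\le\dots\le x_M$. Front $\alpha$ joins $u_{\alpha-1}$ to $u_\alpha$ and carries one of two labels.

- A *wave* $(i,s_\alpha)$ has $u_\alpha=W_i(u_{\alpha-1},s_\alpha)$, size $b_\alpha=|s_\alpha|$ and speed $\sigma_\alpha=\sigma_i(u_{\alpha-1},s_\alpha)$.
- A *defect* is an arbitrary jump, with size $b_\alpha=|u_\alpha-u_{\alpha-1}|$.

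Defects are the non-physical fronts of [Br, BJ]. Fronts of size zero are deleted. Let $V$ be the total size of the waves and $Z$ that of the defects. For $\alpha<\beta$ set
$$w_{\alpha\beta}=\begin{cases}0&\text{if $\beta$ is a defect},\\ [\sigma_\alpha-\sigma_\beta]^+&\text{if $\alpha,\beta$ are waves of different families},\\ 1&\text{otherwise},\end{cases}
\qquad Q=\sum_{\alpha<\beta}w_{\alpha\beta}b_\alpha b_\beta .$$

The first three moves act on adjacent fronts $\alpha$ and $\beta=\alpha+1$, where $\beta$ is a wave $(j,r)$. Each keeps the left state of the pair and ends with a defect that restores the right state.

1. **Swap.** If $\alpha=(i,s)$ with $i\ne j$ and $\sigma_\alpha>\sigma_\beta$, replace the pair by $(j,r)$, $(i,s)$ and a defect.
2. **Merge.** If $\alpha=(j,s)$ and $\sigma_\alpha>\sigma_\beta$, replace the pair by $(j,s+r)$ and a defect.
3. **Pass.** If $\alpha$ is a defect, replace the pair by $(j,r)$ and a defect.

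The *amount* of such a move is $I=w_{\alpha\beta}b_\alpha b_\beta$. The fourth move acts on a single defect.

4. **Resolve.** Cut the segment joining its two states into short pieces. By (W1) and the inverse function theorem, replace each piece by one wave of each family. The new waves have total size at most $C$ times the size of the defect.

**Lemma 2.2.** *There are $C_0,L,K\ge1$ and $\delta_0>0$ with the following property. Put $\Upsilon=V+LZ+KQ$, and suppose $\Upsilon\le\delta_0$ and $|u_0-u^*|\le\delta_0$. Then moves 1–3 lower $\Upsilon$ by at least $I$ and raise $Z$ by at most $C_0I$. Move 4 does not raise $\Upsilon$.*

*Proof.* All states are within $C\delta_0$ of $u^*$. Primes denote values after the move. We claim that moves 1–3 satisfy
$$V'\le V,\qquad Z'\le Z+C_0I,\qquad Q'\le Q-I+C_0(V+Z)I. \tag{2.1}$$

*Swap.* Here $I=|s||r|\Delta$. By (W3), the new defect has size $O(I)$, and
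$$|s||\sigma_\alpha'-\sigma_\alpha|+|r||\sigma_\beta'-\sigma_\beta|=O(I).$$
Also $\sigma'_\alpha-\sigma'_\beta=\Delta+R_1-R_2\ge\Delta/2$, so the reordered pair has weight zero. The weights are bounded and are Lipschitz in the speeds. Hence the terms of $Q$ involving any third front $\gamma$ increase by at most $CIb_\gamma$.

*Merge.* Here $I=|s||r|$. The difference $W_j(W_j(u,s),r)-W_j(u,s+r)$ vanishes for $s=0$ and for $r=0$, so it is $O(I)$. The new speed differs from $\sigma_\alpha$ by $O(|r|)$ and from $\sigma_\beta$ by $O(|s|)$. Since $|s+r|\le|s|+|r|$, the terms involving $\gamma$ again increase by at most $CIb_\gamma$.

*Pass.* Here $I=b_\alpha|r|$. Since $D_uW_j(u,r)=\mathrm{Id}+O(|r|)$, the defect grows by $O(I)$. The speed of the wave changes by $O(b_\alpha)$, and the weight of the pair drops to zero.

This proves (2.1). Resolving a defect of size $b$ gives
$$V'\le V+C_0b,\qquad Z'=Z-b,\qquad Q'\le Q+C_0(V+Z)b.$$
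Now take $L=C_0+2$, $K=LC_0+2$, and $\delta_0$ small with $KC_0\delta_0\le1$. ∎

### 2.3 The scheme

Let $\bar u$ satisfy (1.2) and let $\varepsilon>0$ be small. Sample $\bar u$ to obtain a step function $\bar u^\varepsilon$ with finitely many jumps, such that $\|\bar u^\varepsilon-\bar u\|_\infty\le\varepsilon$ and $\operatorname{TV}\bar u^\varepsilon\le\operatorname{TV}\bar u$. Label all its jumps as defects.

At each time $k\varepsilon$, $k\geq0$, resolve all defects into waves of size at most $\varepsilon$. Let $N$ be the total number of waves then present. Until time $(k+1)\varepsilon$, use these rules.

- The $\ell$-th wave from the left moves with velocity $\sigma_\alpha+\varepsilon\ell/N$.
- Defects move with a fixed velocity larger than $1+\sup_i\|\sigma_i\|_\infty$.
- Suppose two adjacent fronts have the same position, the right one is a wave, and the left one is at least as fast. Apply move 1, 2 or 3 to the leftmost such pair, update the velocities, and repeat.

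If both fronts of the pair are waves, then $\sigma_\alpha-\sigma_\beta\ge\varepsilon/N$, so the move is allowed. Let $u^\varepsilon(t,x)$ be the resulting step function. The moves do not change it at the instant they are made.

**Proposition 2.3.** *If $\delta$ is small, the scheme is defined for all time and makes finitely many moves in bounded time intervals. Moreover:*

*(a) $V+Z\le C\operatorname{TV}\bar u$, and the sum of all amounts $I$ is at most $C\operatorname{TV}\bar u$;*

*(b) contact waves, and waves of shock families with $s>0$, have size at most $\varepsilon$;*

*(c) $\int_0^\infty Z(t)\,dt\le C\varepsilon$.*

*Proof.* Initially $\Upsilon\le C\operatorname{TV}\bar u$. Lemma 2.2 gives (a) for as long as the scheme runs.

Consider one time step. Every strength that occurs is a nonzero sum of some of the $N$ starting strengths. All wave sizes are therefore at least some $b_*>0$. Each swap or merge has $I\ge b_*^2\varepsilon/N$, so there are finitely many of them, and they create finitely many defects. The number of waves to the right of a given defect never increases, and it drops by one at each pass of that defect. So there are finitely many passes too.

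By (W2), adjacent waves of one contact family have equal speeds and never merge. In a merge within a shock family, at least one strength is negative, so $s+r\le\max(s,r)$. Swaps and passes preserve strengths. This proves (b).

Each step starts with $Z=0$. During the step, $Z$ is at most $C_0$ times the sum of the amounts in that step. Multiplying by $\varepsilon$ and summing over the steps gives (c). ∎

By (a), the bound on velocities and Helly's theorem, a subsequence satisfies $u^\varepsilon(t)\to u(t)$ in $L^1_{\rm loc}$ for every $t$. The limit satisfies (1.3) and $u(0)=\bar u$.

For any smooth $g,F$, parts (a) and (c) give
$$g(u^\varepsilon)_t+F(u^\varepsilon)_x=\sum_{\text{waves}}\big([F]_\alpha-\sigma_\alpha[g]_\alpha\big)\,\delta_{x=x_\alpha(t)}+e^\varepsilon, \tag{2.2}$$
where $[\,\cdot\,]_\alpha$ is the jump across front $\alpha$. The measure $e^\varepsilon$ has mass at most $C\varepsilon(1+T)$ on $[0,T]\times\mathbb R$. Except at a discrete set of times, no wave shares its position with another front.

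## 3. Waves of equal speed commute

**Proposition 3.1.** *Under (H1)–(H3), the shock curves and the LD leaves can be parametrized so that they form a wave system.*

*Proof.* Fix an eigenvalue $\sigma^*$ of $Df(u^*)$, and let $\mathcal C=\{i:\lambda_i(u^*)=\sigma^*\}$. By Lemma 2.1(a), each such cluster can be treated separately. All indices below belong to $\mathcal C$.

We take the speed as an extra variable. Near $z^*=(u^*,\sigma^*)$ write $z=(u,\sigma)$ and set
$$G(z)=f(u)-\sigma u,\qquad \xi_i(z)=\lambda_i(u)-\sigma .$$
For $J\subset\mathcal C$, put
$$\Lambda_J=\{\xi_j=0\text{ for all }j\in J\},\qquad E_J=\bigoplus_{j\in J}E_j .$$
We identify $X\in\mathbb R^n$ with $(X,0)$. Let $\Pi_i(u)$ be the projection onto $E_i(u)$ along the other summands.

**Step 1: consequences of the conservation form.** Let $X,Y$ be smooth sections of $E_i,E_j$. Differentiating $Df\,Y=\lambda_jY$ along $X$ gives
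$$D^2f(X,Y)+(Df-\lambda_j)\partial_XY=(X\lambda_j)Y. \tag{3.1}$$
Suppose $i\ne j$ and $\lambda_i=\lambda_j=\sigma$ at some point. The symmetry of $D^2f$ gives there
$$(Df-\sigma)[X,Y]=(X\lambda_j)Y-(Y\lambda_i)X .$$
The left side is in the range of the diagonalizable matrix $Df-\sigma$, and the right side is in its kernel. Both therefore vanish:
$$X\lambda_j=Y\lambda_i=0,\qquad [X,Y]\in\ker(Df-\sigma). \tag{3.2}$$

For a GNL family $k$, rescale $\theta$ so that $X_k=\partial_\theta H_k(\cdot,0)$ satisfies $X_k\lambda_k=1$. Differentiate the identity in (H2) once and twice at $\theta=0$, apply $\Pi_k$, and use (3.1). This gives
$$\mu_k(u,\theta)=\lambda_k(u)+\theta/2+O(\theta^2). \tag{3.3}$$

The differentials $d\xi_i(z^*)$ are linearly independent. Indeed, suppose $\sum c_i\,d\xi_i=0$. Evaluating on $X_k$ and using (3.2) gives $c_k=0$ for every GNL family $k$. The remaining coefficients satisfy $\sum c_i=0$ and $\sum c_i\,d\lambda_i=0$, so they vanish by (H3). In particular, $d\lambda_i(u^*)\ne d\lambda_j(u^*)$ for $i\ne j$.

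Fix coordinates centred at $z^*$ that include all the $\xi_i$. Each $\Lambda_J$ is a coordinate subspace, and
$$\ker D_uG=E_J\quad\text{on a dense subset of }\Lambda_J . \tag{3.4}$$

**Step 2: LD families.** Let $J$ consist of LD families. By (3.2) and linear degeneracy, $E_J$ is tangent to $\Lambda_J$. On $\Lambda_J$, brackets of sections of $E_J$ lie in $\ker D_uG$, by (3.2) and the integrability of each $E_j$. By (3.4) and continuity they lie in $E_J$.

By Frobenius' theorem, $E_J$ foliates $\Lambda_J$. Call the local leaves *$J$-leaves*. If $J\subset J'$, then the $J$-leaf through a point of $\Lambda_{J'}$ lies in the $J'$-leaf through that point.

**Step 3: rigidity.** *A smooth germ $\psi$ that preserves $G$ and $\sigma$, fixes $z^*$, and has $D\psi(z^*)=\mathrm{Id}$ is the identity.*

In a small coordinate box, consider one of the connected open orthants on which every $\xi_i$ has a fixed sign. The map $(G,\sigma)$ is locally injective there. Hence the fixed points of $\psi$ form an open and closed subset of the orthant.

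To see that this subset is nonempty, take $z$ in the orthant with every $|\xi_i|=\rho$ and all other coordinates zero. Then $\psi(z)-z=(e,0)$ with $|e|\le C\rho^2$. By (H1), $|D_uG(z)e|\ge c\rho|e|$. On the other hand, $G(\psi(z))=G(z)$ gives $|D_uG(z)e|\le C|e|^2$. Thus $e=0$ for small $\rho$.

So $\psi$ is the identity on every orthant, and hence everywhere by continuity.

**Step 4: GNL families.** For a GNL family $k$, use (3.3) to solve $\mu_k(u,\theta)=\sigma$ for $\theta=\theta_k(z)$. Define
$$\iota_k(z)=\big(H_k(u,\theta_k(z)),\sigma\big).$$
This map preserves $G$ and $\sigma$, fixes $z^*$, and has
$$D\iota_k(z^*)=\mathrm{Id}-2X_k\otimes d\xi_k .$$
By (3.2), these linear maps are commuting reflections, and the $k$-th one fixes $E_j(u^*)$ pointwise for $j\ne k$. Step 3 now gives
$$\iota_k^2=\mathrm{id},\qquad \iota_k\iota_l=\iota_l\iota_k . \tag{3.5}$$

Next, *$\iota_k$ maps $\{j\}$-leaves to $\{j\}$-leaves for each LD family $j$.* Let $z\in\Lambda_{\{j\}}$, let $X\in E_j$ be a unit vector, and put $X'=D\iota_k(z)X$. Since $\iota_k$ preserves $G$ and $\sigma$, we have $X'\in\ker D_uG(\iota_kz)$. Since $X'$ is close to $X$, we have $\Pi_jX'\ne0$. Hence $\xi_j(\iota_kz)=0$.

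Thus $\iota_k$ is a local diffeomorphism of $\Lambda_{\{j\}}$. By (3.4), $X'\in E_j$ for a dense set of $z$, and hence for all $z$. This proves the claim.

**Step 5: invariant strengths.** For each $i$ we construct a smooth map $y_i(z)\in E_i(u^*)$ such that:

- $dy_i(z^*)=\Pi_i(u^*)\,du$;
- $y_i$ is constant on $\{j\}$-leaves for every LD family $j\ne i$;
- $y_i\circ\iota_k=y_i$ for every GNL family $k\ne i$.

Start with $y=\Pi_i(u^*)(u-u^*)$. Go through the nonempty sets $J$ of LD families in $\mathcal C\setminus\{i\}$, in order of decreasing cardinality. Let $\rho_J$ be the coordinate projection onto $\Lambda_J$. Let $\pi_J:\Lambda_J\to\Lambda_J$ be the projection along $J$-leaves onto a transversal through $z^*$. Replace $y$ by
$$y+(y\circ\pi_J-y)\circ\rho_J .$$
The new function is constant on $J$-leaves. Its differential at $z^*$ is unchanged, because $D\pi_J(z^*)-\mathrm{Id}$ takes values in $E_J\subset\ker\Pi_i$.

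The replacement does not alter $y$ on $\Lambda_{J'}$ for any earlier set $J'$. Indeed, $\rho_J$ maps $\Lambda_{J'}$ into $\Lambda_{J\cup J'}$. The set $J\cup J'$ strictly contains $J$, so it has already been treated. By Step 2, $y\circ\pi_J=y$ on $\Lambda_{J\cup J'}$.

Finally, average $y$ over the group generated by the $\iota_k$ with $k\ne i$, as in Bochner's linearization argument. This group is finite by (3.5). By Step 4, averaging preserves the first two properties, and it produces the third.

**Step 6: parametrization.** Write $z\sim_iz'$ if $z'=\iota_iz$ when $i$ is GNL, or if $z,z'$ lie on one $\{i\}$-leaf when $i$ is LD. Thus $(u,\sigma)\sim_i(u',\sigma)$ says exactly that $u,u'$ are joined by an $i$-discontinuity of speed $\sigma$. Define its strength to be
$$s=y_i(u',\sigma)-y_i(u,\sigma).$$
By the first property of $y_i$, this is a smooth parameter on the shock curve or leaf through $u$. It defines $W_i$ and $\sigma_i$, and (W1) holds. In the GNL case, identify $E_i(u^*)$ with $\mathbb R$ through $X_i(u^*)$. Then $s$ has the sign of $\theta$, and (3.3) gives (W2).

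**Step 7: commutation.** Suppose $\Delta=0$. The two waves have a common speed, so $z_0\sim_iz_1\sim_jz_2$, with strengths $s$ and $r$. There is a point $z_3$ with $z_0\sim_jz_3\sim_iz_2$:

- If $j$ is GNL, take $z_3=\iota_jz_0$ and use Step 4.
- If $i$ is GNL and $j$ is LD, take $z_3=\iota_iz_2$ and use Step 4.
- If both are LD, then $z_1\in\Lambda_{\{i,j\}}$, and $z_0,z_2$ lie on its $\{i,j\}$-leaf. Inside this leaf, the $\{j\}$-leaf through $z_0$ and the $\{i\}$-leaf through $z_2$ are transversal and have complementary dimensions. Take their intersection point.

By Step 5,
$$y_i(z_2)-y_i(z_3)=y_i(z_1)-y_i(z_0)=s,\qquad y_j(z_3)-y_j(z_0)=y_j(z_2)-y_j(z_1)=r .$$
All four discontinuities have the same speed. Hence $R_0=R_1=R_2=0$, and Lemma 2.1(b) gives (W3). ∎

**Proof of Theorem 1.** Run the scheme with the wave system of Proposition 3.1. Every wave satisfies the Rankine–Hugoniot condition. By (2.2), the limit is a weak solution.

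Let $(\eta,q)$ be an entropy pair with $\eta$ convex. Across a contact wave, $[q]-\sigma[\eta]=0$. Along a shock curve, differentiating (H2) gives Lax's identity
$$\partial_\theta\big([q]-\mu_i[\eta]\big)=\partial_\theta\mu_i\,\big(\eta(u)-\eta(H_i)-D\eta(H_i)(u-H_i)\big)\ge0 .$$
So $[q]-\sigma[\eta]$ is nonpositive for $s<0$ and is $O(s^3)$ for $s>0$. Proposition 2.3(a),(b) and (2.2) give the entropy inequality in the limit. ∎

## 4. Three physical systems

### 4.1 The elastic string

For $\mathbf w,\mathbf v\in\mathbb R^d$ with $d\ge2$, consider
$$\mathbf w_t=\mathbf v_x,\qquad \mathbf v_t=(T(r)\mathbf e)_x,\qquad r=|\mathbf w|,\quad \mathbf e=\mathbf w/r .$$

**Corollary.** *Theorem 1 applies at every state with $r,T,T'>0$ and $T''\neq0$. This includes the states with $T'=T/r$, where the longitudinal and transverse speeds cross.*

*Proof.* The longitudinal speeds $\lambda=\pm\sqrt{T'}$ are GNL, with eigenvectors $(\mathbf e,-\lambda\mathbf e)$. The transverse speeds $\lambda=\pm\sqrt{T/r}$ are LD, with eigenspaces $\{(\mathbf n,-\lambda\mathbf n):\mathbf n\perp\mathbf e\}$. Their leaves are the level sets of $(r,\mathbf v+\lambda\mathbf w)$. This gives (H1).

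The shock curves are
$$(\mathbf w+\theta\mathbf e,\ \mathbf v-\mu\theta\mathbf e),\qquad \mu^2=\frac{T(r+\theta)-T(r)}{\theta},$$
which gives (H2). Condition (H3) is vacuous. ∎

### 4.2 Ducts and two-phase flow

Each fluid is described by its pressure $p$, velocity $v$ and specific entropy $S$. Its enthalpy $h=e+p/\rho$ is smooth and satisfies $dh=\vartheta\,dS+dp/\rho$. We assume $\rho,\vartheta,\partial_p\rho>0$ and GNL acoustic fields, as for a polytropic gas. Put $\mathcal E=e+v^2/2$ and $B=h+v^2/2$.

Flow in a duct of cross-section $a>0$ has unknown $u=(a,p,v,S)$ and equations
$$\begin{gathered}a_t=0,\qquad (a\rho)_t+(a\rho v)_x=0,\\ (a\rho v)_t+(a\rho v^2+ap)_x=p\,a_x,\qquad (a\rho\mathcal E)_t+(a\rho vB)_x=0.\end{gathered} \tag{4.1}$$

**Theorem 2.** *Let $v^*=0$. There is $\delta>0$ such that, if (1.2) holds and $a$ has finitely many discontinuities, then there is a global $u$ with $u(0)=\bar u$ and the bounds (1.3) such that:*

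- *(4.1) holds away from the discontinuities of $a$;*
- *$(a\rho S)_t+(a\rho vS)_x\ge0$;*
- *at each discontinuity of $a$ and for a.e. $t$, either the traces satisfy $v_-=v_+=0$ and $p_-=p_+$, or the traces of $a\rho v$, $B$ and $S$ agree on the two sides.*

No sign condition is imposed on the velocity.

The Baer–Nunziato model [BN], without relaxation terms, has unknown $u=(a,p_1,v_1,S_1,p_2,v_2,S_2)$. With $a_1=a\in(0,1)$ and $a_2=1-a$, its equations are, for $k=1,2$,
$$\begin{gathered}a_t=-v_1a_x,\qquad (a_k\rho_k)_t+(a_k\rho_kv_k)_x=0,\\
(a_k\rho_kv_k)_t+(a_k\rho_kv_k^2+a_kp_k)_x=p_2\,\partial_xa_k,\\
(a_k\rho_k\mathcal E_k)_t+(a_k\rho_kv_kB_k)_x=p_2v_1\,\partial_xa_k .\end{gathered} \tag{4.2}$$
Its Riemann problem is studied in [AW]. The global weak existence results I know near $v_1=v_2$ concern viscous variants, for example [KN].

**Theorem 3.** *Let $v_1^*=v_2^*$. There is $\delta>0$ such that, if (1.2) holds and $\bar a$ is continuous, then (4.2) has a global solution with $u(0)=\bar u$ satisfying (1.3). The function $a(t,\cdot)$ is continuous, and $(a_k\rho_kS_k)_t+(a_k\rho_kv_kS_k)_x\ge0$ for $k=1,2$.*

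Write either system as
$$g(u)_t+F(u)_x=P(u)\,a_x .$$
Where $a(t,\cdot)$ is continuous, the measure $a_x$ has no atoms, so the right side is unambiguous.

**Proof of Theorems 2 and 3.** We use the notation of (4.2). For the duct, the gas plays the role of phase 2, with $a_2=a$ and $v_1=0$, and the other phase-1 quantities are omitted. Put $w=v_2-v_1$ and $m=a_2\rho_2w$.

*The wave system.* There are three kinds of waves.

- *Acoustic waves* follow the Euler shock curves of one phase. They leave $a$ and the other phase fixed.
- The *entropy wave* has speed $v_2$. It adds its strength to $S_2$ and changes nothing else.
- The *interface wave* has speed $v_1$. It adds its strength to $(a,S_1)$, or to $a$ alone for the duct. It preserves $v_1$, $S_2$, $m$ and $h_2+w^2/2$. For (4.2) it also preserves $a_1p_1+a_2p_2+mw$.

The interface wave is well defined and smooth, because $(w,p_2)\mapsto(m,h_2+w^2/2)$ has invertible differential at $w=0$. Conditions (W1) and (W2) are immediate.

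Acoustic waves of different phases have $R_0=R_1=R_2=0$. The only other pair whose speeds can agree at $u^*$ is the entropy and interface pair. For this pair, $\Delta=\pm w$ at the middle state, and $dw\ne0$.

Both families preserve the set $\{w=0\}$. On it, the interface wave fixes $(p_2,v_2,S_2)$ and acts on the other variables independently of $S_2$. The two waves therefore commute and keep their speeds. Lemma 2.1 gives (W3).

*Jump relations.* Acoustic and entropy waves satisfy $[F]=\sigma[g]$ and $[a]=0$. Along an interface leaf, $m\,dw+a_2\,dp_2=0$. Hence
$$d(mv_2+a_2p_2)=p_2\,da_2,\qquad d(a_1p_1)=p_2\,da_1 .$$
On the leaf, the energy components of $F-v_1g$ equal $v_1$ times its momentum components, up to constants. So $dF-\sigma\,dg=P\,da$ there. An interface wave with left state $u_-$ thus satisfies
$$[F]-\sigma[g]=P(u_-)[a]+O(|s|^2). \tag{4.3}$$

All waves satisfy the mass jump relations exactly. Contact waves produce no entropy. Weak acoustic shocks produce entropy of the correct sign, and acoustic waves with $s>0$ produce $O(s^3)$.

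Now run the scheme, with one change for the duct. At each discontinuity of $a$, start with a single interface wave carrying the whole jump of $\bar a^\varepsilon$, followed by a defect. Call this wave a *junction front*. Proposition 2.3 still holds, except that junction fronts are exempt from (b). We obtain a limit $u$ satisfying (1.3). By (2.2), it satisfies the entropy inequalities.

*Uniform convergence of $a^\varepsilon$.* The jump of $a$ across a wave is either zero or a component of its strength. So after the first resolution, every defect has $[a]=0$. Thus $a^\varepsilon$ jumps only across interface waves created at $t=0$. These waves keep their strengths and their order.

For the duct they move with velocity at most $\varepsilon$. Hence $a^\varepsilon\to a$ locally uniformly away from the junctions.

For (4.2), let $X(t)\le Y(t)$ be two such waves. Their velocities differ from the adjacent value of $v_1$ by at most $\varepsilon$. The mass jump relations give
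$$\frac d{dt}\int_X^Ya_1^\varepsilon\rho_1^\varepsilon\,dx=O(\varepsilon+Z(t)).$$
By Proposition 2.3(c),
$$Y(0)-X(0)\le C\big(Y(t)-X(t)\big)+C\varepsilon(1+t).$$
If $\omega$ is a modulus of continuity of $\bar a$, it follows that
$$|a^\varepsilon(t,x)-a^\varepsilon(t,x')|\le\omega\big(C|x-x'|+C\varepsilon(1+t)\big)+2\varepsilon .$$
So for each $t$, $a^\varepsilon(t)$ converges locally uniformly to a continuous function $a(t)$.

*The source term.* Let $\varphi$ be a test function, supported away from the junctions in the duct case. Put $\gamma^\varepsilon=\varphi\,P(u^\varepsilon(t,x-))$. By (2.2), (4.3) and Proposition 2.3(b), it suffices to show for each $t$ that
$$\int\gamma^\varepsilon\,da^\varepsilon\to\int\varphi P(u)\,da .$$
Dominated convergence in $t$ then gives the equations.

Integration by parts gives
$$\Big|\int\gamma^\varepsilon\,d(a^\varepsilon-a)\Big|\le\operatorname{TV}\gamma^\varepsilon\,\sup_{\operatorname{supp}\varphi(t,\cdot)}|a^\varepsilon-a|\to0 .$$
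By Helly's theorem, every subsequence of $\gamma^\varepsilon$ has a further subsequence that converges to $\varphi P(u)$ off a countable set. Since $da$ has no atoms on the support, the claim follows. This proves Theorem 3 and the first two assertions of Theorem 2.

*The junction conditions.* We use a second idea from [AMS]: control the variation of the trace of the flux instead of the trace of the solution.

Consider the junction front issued from $x_0$. Its size $b$ is bounded below independently of $\varepsilon$. Let $u^\varepsilon_\pm(t)$ be its two states. They change only in swaps and passes involving this front.

A swap with a wave $\gamma$ has $I=b\,b_\gamma|\sigma_\gamma|$. By the Rankine–Hugoniot condition and (W3), the jump of $F$ across $\gamma$ is $O(b_\gamma|\sigma_\gamma|)$ both before and after the swap. The new defect is $O(I)$. Hence $F(u_\pm^\varepsilon)$ changes by $O(I/b)$. The same bound holds for a pass.

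By Proposition 2.3(a), $F(u^\varepsilon_\pm)$ has uniformly bounded variation in time. Along a subsequence it converges pointwise to a function $F_\pm(t)$.

Integrate (2.2) against a test function of $t$, over the region between $x_0-\kappa$ and the junction front. As $\varepsilon\to0$, the time derivative and the source contribute at most
$$C\kappa+C\operatorname{TV}\big(a;[x_0-2\kappa,x_0)\big).$$
Letting $\kappa\to0$ gives $F_-(t)=F(u(t,x_0-))$ for a.e. $t$. The same argument applies on the right.

Fix such a $t$, and let $(\hat u_-,\hat u_+)$ be a cluster point of $(u^\varepsilon_-(t),u_+^\varepsilon(t))$. The states $\hat u_\pm$ share the values of $a\rho v$, $B$ and $S$. They have the same values of $a$ and $F$ as the traces $u(t,x_0\pm)$.

If the mass flux vanishes, all four velocities vanish and $\hat p_-=\hat p_+$. The momentum flux then gives $p_\pm=\hat p_\pm$.

Otherwise $F$ determines $B$. Since $\partial_Sh=\vartheta>0$, the functions $(a,\ a\rho v,\ a\rho v^2+ap,\ B)$ are coordinates near $u^*$. Hence $u(t,x_0\pm)=\hat u_\pm$. This proves Theorem 2. ∎

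## 5. Counterexamples

In this section $u^*=0$, $\delta>0$ is arbitrarily small, and $N$ is arbitrarily large.

**Example 1: without (H2), there may be no solution.** The system
$$u_t+(u^2/2)_x=0,\qquad w_t+(u^3/3)_x=0$$
has speeds $u$ and $0$, with eigenvectors $(1,u)$ and $(0,1)$. It satisfies (H1) and (H3).

Take $\bar u=-\delta\operatorname{sgn}x$ and $\bar w=0$. The entropy inequalities force $u(t)=\bar u$. Then $w_t$ is a Dirac mass of weight $2\delta^3/3$ at $x=0$. So there is no bounded entropy solution.

The other examples are built on the system
$$\phi_t+\phi_x=0,\qquad \big((\mathrm{Id}+M(\phi))m\big)_t+\big(M(\phi)m\big)_x=0,$$
with $m\in\mathbb R^2$ and $M(0)=0$. In the variables $(\tau,x)$, where $\tau=t-x$, it reads
$$\phi=\phi(\tau),\qquad m_\tau+M(\phi(\tau))\,m_x=0 .$$
An eigenvalue $c$ of $M$ gives the characteristic speed $c/(1+c)$.

We prescribe constant values of $\phi$ on finitely many consecutive unit intervals starting at $\tau=1$, and set $\phi=0$ elsewhere. The equations are then solved successively as linear problems, so bounded weak solutions are unique. In each example the data have total variation $O(\delta)$, uniformly in $N$.

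**Example 2: without a smooth eigenbasis, the BV bound fails.** Let $\phi\in\mathbb R^2$ and
$$M=\begin{pmatrix}\phi_1&\phi_2\\ \phi_2&-\phi_1\end{pmatrix}.$$
This system has the strictly convex entropy $|\phi|^2+m\cdot(\mathrm{Id}+M)m$ near $0$, but its eigenvectors are discontinuous at $\phi=0$.

For $1\le k\le N$, let the $k$-th value of $\phi$ be $(2^{-k}\delta,0)$ for odd $k$ and $(0,2^{-k}\delta)$ for even $k$. Let $\bar m$ have a single jump at $x=0$, of size $\delta$ and direction $(1,1)$.

Successive eigenbases differ by $45^\circ$. So each step splits every jump into two jumps, each smaller by the factor $2^{-1/2}$. The final positions $\sum\pm2^{-k}\delta$ are distinct. Hence $\operatorname{TV}m(t)=2^{N/2}\delta$ for large $t$.

**Example 3: without (H3), the BV bound fails.** Let $\phi$ be scalar and $M=\operatorname{diag}(\phi+\phi^2,-\phi+\phi^2)$. Add the equation
$$w_t+(\phi m_1m_2)_x=0 .$$
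All fields are LD. The eigenvector for $m_i$ has $w$-component $\phi m_{3-i}/\lambda_i$, which is smooth, so (H1) holds. Three speeds vanish at $0$. Their gradients $d\phi,-d\phi,0$ are distinct but collinear.

Put $h=\delta/N$, and let $\phi$ repeat the values $h,-h,-h,h$ a total of $N$ times. Take
$$\bar m_1=\delta\mathbf 1_{x<0},\qquad \bar m_2=\delta\mathbf 1_{x>0},\qquad \bar w=0 .$$
The supports of $m_1$ and $m_2$ overlap during the first half of each period.

The first period contributes $\delta^2h\,(T_0-T_1)$ to $\int\phi m_1m_2\,dt$. Here $T_0,T_1$ are the tent functions of height one on $[h^2-h,h^2+h]$, with peaks at $0$ and $2h^2$. Each later period shifts this contribution by $4h^2$.

For large $t$ we have $w=-\partial_x\int_0^\infty\phi m_1m_2\,dt$. If $\delta<1/4$, no peak is an endpoint of a tent. So $w$ jumps by at least $2\delta^2$ at each of the points $2kh^2$, $0\le k<2N$. Thus $\operatorname{TV}w(t)\ge4N\delta^2$.

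**Example 4: under (H1)–(H3), Lipschitz dependence can fail.** Let $M=\operatorname{diag}(\phi,0)$ and add the equation
$$w_t+(m_1m_2-w)_x=0 .$$
The speeds are $1$, $\phi/(1+\phi)$, $0$ and $-1$. All fields are LD, and (H1)–(H3) hold.

Put $h=\delta/N$, and let $\phi$ repeat the values $h,-h$ a total of $N$ times. For $0\le\xi<h$, take
$$\bar m_1=\delta\mathbf 1_{x<\xi-h},\qquad \bar m_2=\delta\mathbf 1_{x>0},\qquad \bar w=0 .$$
The jump of $m_1$ makes $N$ round trips between $\xi-h$ and $\xi$. The function $\tilde w=w-m_1m_2$ solves
$$\tilde w_t-\tilde w_x=-(m_1m_2)_t .$$
The source has total mass $2N\delta^2\xi$. It is carried by the path of the jump, which meets each line $x+t=\text{const}$ at most once. So $\|w(t)\|_{L^1}=2N\delta^2\xi$ for large $t$, while $w\equiv0$ when $\xi=0$.

These two initial data are at $L^1$ distance $\delta\xi$, and the ratio $2N\delta$ is unbounded. By the scaling $(t,x)\mapsto(\kappa t,\kappa x)$, the same ratio occurs at any fixed positive time. Thus Glimm's BV bound extends to crossing speeds, but the Lipschitz semigroup of the strictly hyperbolic theory [Br, BB] does not.
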